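# The Hilb-vs-Quot conjecture and Cherednik's coincidence conjectures for all plane curve singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hilbert zeta function of a plane curve singularity is obtained from the Quot zeta function of its normalization by the substitution $q\mapsto qt$, as conjectured by Cherednik and by Kivinen–Trinh. The result holds with parabolic structure, in every characteristic, for any number of branches, and for non-reduced curves. We compute both series by one formula in the double affine Hecke algebra (DAHA). This also proves Cherednik's conjecture that the motivic and DAHA superpolynomials of algebraic links colored by rows coincide.

## 1. Introduction

Let $k=\mathbb F_q$ and $A=k[[x,y]]$, and write $\ell$ for dimension over $k$. A *curve* is a finite sum $C=\sum c_iC_i$ of distinct branches $C_i=\{f_i=0\}$ with weights $c_i\ge1$. As in [C1], each branch is assumed to have normalization $\mathcal O_i\cong k[[z]]$. Put
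$$E^{\rm Hilb}=A\big/\big(\textstyle\prod f_i^{c_i}\big),\qquad E^{\rm Quot}=\bigoplus_i\mathcal O_i^{\oplus c_i}.$$
For either module $E$, define
$$Z_C=\sum_{M\subset E}t^{\ell(E/M)}\prod_{j=0}^{\operatorname{gen}(M)-1}(1-q^ju).$$
The sum is over $A$-submodules of finite colength, and $\operatorname{gen}(M)$ is the minimal number of generators.

Let $D=\{x=0\}$ be a smooth branch not contained in $C$. The parabolic refinement of $Z_C$ is a sum over chains of submodules:
$$\Phi_{C,D}(w_1,\dots,w_r)=\sum_{E\supset M_0\supset\dots\supset M_r=xM_0}t^{\ell(E/M_0)}\prod_i w_i^{\ell(M_{i-1}/M_i)} .$$
As $r$ varies, this defines a symmetric function whose degree is the intersection number $C\cdot D$. It depends only on the pair $(C,D)$, not on coordinates.

The *type* of $C$ is its equisingularity class together with the weights. It is recorded by the tree of infinitely near points with its proximity relations. The type of $(C,D)$ is that of $C+D$ with $D$ marked.

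### The conjectures and previous results

Cherednik [C3], [C1, Conj. 9.6] conjectured that, for reduced curves, $Z^{\rm Hilb}$ is obtained from $Z^{\rm Quot}$ by $q\mapsto qt$. Kivinen and Trinh [KTr, Conj. 1, 2] stated this *Hilb-vs-Quot conjecture* over $\mathbb C$ for any number of branches, and refined it to $\Phi$. Huang, Jiang and Oblomkov [HJO1, (9.9)] proposed a version for thickened curves. Cherednik's other conjecture [C1, Conj. 9.1] identifies $Z^{\rm Quot}$, suitably normalized, with the DAHA superpolynomial of [CD].

The best previous results I know are the following.

* Hilb-vs-Quot was proved for $y^n=x^d$ with $n,d$ coprime by Kivinen [Ki], following the cases $n\le3$ in [ORS, KTr]. Non-reduced nodes are studied in [Lu, HJO2].
* For a single branch with any weight, Oblomkov [O1, O2] proved polynomiality, equisingular invariance and an elliptic Hall formula on the Quot side, even in the Grothendieck ring. The paper [O2] explicitly does not treat Hilbert schemes. For the Quot side of torus links, see [BHM, KO].
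* Kivinen and Tsai [KTs] computed the tamely ramified orbital integrals, which correspond to $t=1$. Maulik [Mau] computed the Euler characteristics of the Hilbert schemes, which correspond to $q=1$.

### New results

**Theorem A (Hilb-vs-Quot).** *For each type there is a symmetric function $\mathbf\Phi(Q,t)$ with coefficients in $\mathbb Z[Q][[t]]$ such that every pair $(C,D)$ of that type, over every finite field $\mathbb F_q$, satisfies*
$$\Phi^{\rm Quot}_{C,D}=\mathbf\Phi(q,t),\qquad \Phi^{\rm Hilb}_{C,D}=\mathbf\Phi(qt,t).$$
*Likewise $Z_C^{\rm Quot}=\mathbf Z(q,t,u)$ and $Z_C^{\rm Hilb}=\mathbf Z(qt,t,u)$, where $\mathbf Z\in\mathbb Z[Q,u][[t]]$ depends only on the type of $C$. Over $\mathbb C$ the same formulas hold for virtual weight polynomials, with $q$ the class of $\mathbb A^1$.*

To treat both cases at once, set
$$Q=q\ \text{ in the Quot case},\qquad Q=qt\ \text{ in the Hilb case},$$
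and put $F_{C,D}[X]=\Phi_{C,D}[(1-t)X]$ in plethystic notation. Let $P_\lambda=P_\lambda(X;Q,t)$ be the Macdonald polynomials, and let $n(\lambda)=\sum(i-1)\lambda_i$. We use the following normalization of the Bergeron–Garsia operator:
$$\nabla P_\lambda=Q^{\binom{|\lambda|}2-n(\lambda')}\,t^{n(\lambda)}P_\lambda .$$

**Theorem B (blow-up formula).** *Suppose $D$ is not tangent to any branch of $C$. Let $\Delta$ be the exceptional curve of the blow-up of the origin, and let $C'_p$ be the germ at $p\in\Delta$ of the strict transform of $C$. In both cases,*
$$F_{C,D}=\nabla\prod_{p}F_{C'_p,\Delta}.$$

Theorem 6.2 extends this to an explicit formula for every pair $(C,D)$.

**Theorem C (Cherednik's conjectures).** *The motivic superpolynomial $\mathcal H^{mot}(q,t,a)$ of [C1] is given by an element of $\mathbb Z[q,t,a]$ that depends only on the type of $C$. Moreover:*

1. *For reduced $C$, the generalized Galkin–Stöhr $L$-function is $L(q,t,a)=\mathcal H^{mot}(qt,t,a)$.*
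2. *For every algebraic link presented as in [C1, §3.2] and colored by rows, $\mathcal H^{mot}=\mathcal H^{daha}$.*

Theorem A also implies the Oblomkov–Rasmussen–Shende (ORS) conjecture for all curves $y^n=x^{nk}$; see §7. We do not prove the ORS conjecture in general, and we make no claim about purity or about classes in the Grothendieck ring.

### Method

The proof has two geometric inputs. Adding a smooth branch very tangent to $D$ acts on $F_{C,D}$ by an explicit vertex operator of the kind studied in [GHT] (§3). This is where the substitution $q\mapsto qt$ appears. Blowing up acts by *some* linear operator (§4). These facts, with the symmetry $x\leftrightarrow y$, determine all the series (§§5–6).

On the Hilb side we use orbital integrals on $\mathfrak{gl}_n\oplus k((x))^n$, following the viewpoint of [Y, GK]. For these integrals we prove a homogeneity theorem in the style of Waldspurger and DeBacker [DB]. On the Quot side we use saturation and lifting, as in [O2], where the saturation idea is traced to Tsai.

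## 2. Preliminaries

Let $O=k[[x]]$ and $\mathbb K=\mathbb C((t))$. Let $\Lambda=\bigoplus\Lambda^n$ be the ring of symmetric functions over $\mathbb K$. In plethystic brackets, $q,Q,t,u,z$ are treated as monomials, and $\operatorname{Exp}[X]=\sum_jh_j[X]$. In both cases $Q^it^j\ne1$ for $(i,j)\neq(0,0)$, so the $P_\lambda$ are well defined.

For a finite-dimensional $k[y]$-module $G$, put
$$\chi(G)=\sum_{G=G_0\supset\dots\supset G_r=0}\ \prod_i w_i^{\ell(G_{i-1}/G_i)}.$$
This is symmetric because the Hall algebra is commutative [Mac, Ch. II]. By definition,
$$\chi(G)[U+V]=\sum_{H\subset G}\chi(G/H)[U]\;\chi(H)[V].\tag{2.1}$$
For a single variable $w$, it follows that
$$\chi(G)[w]=w^{\ell(G)},\qquad \chi(G)[-w]=\operatorname{mob}(G)\,w^{\ell(G)},\tag{2.2}$$
where $\operatorname{mob}$ is the Möbius function of the submodule lattice. When $y$ is nilpotent, $\operatorname{mob}(G)=(-1)^jq^{\binom j2}$ if $G\cong(k[y]/y)^j$, and $\operatorname{mob}(G)=0$ otherwise.

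For a finite free $O$-module $E$ with an endomorphism $y$, put
$$\Phi(E,y)=\sum_M t^{\ell(E/M)}\chi(M/xM),$$
summed over $y$-stable sublattices. This recovers $\Phi_{C,D}$ for the two modules attached to $C$. The function $\Phi(E,y)$ is multiplicative for the decomposition of $E$ by the eigenvalues of $y$ modulo $x$, since every submodule decomposes accordingly.

**Lemma 2.1.** (a) *$Z_C=\Phi_{C,D}[1-u]$ for every $D$, and $Z_C|_{u=t}=1$.*

(b) *If $y$ is nilpotent on $G$ and $G$ is generated by $r$ elements, then $\chi(G)$ is a combination of Schur functions with at most $r$ rows.*

*Proof.* By (2.1), (2.2) and the $q$-binomial theorem,
$$\chi(M/xM)[1-u]=\sum_{(x,y)M\subset M'\subset M}\operatorname{mob}(M/M')u^{\ell(M/M')}=\prod_{j<\operatorname{gen}(M)}(1-q^ju).$$
This gives the first claim in (a). The second is Möbius inversion in the lattice of submodules of $E$.

The coefficient of $w^j$ in $\chi(G)[W-w]$ is $(-1)^je_j^\perp\chi(G)$. It vanishes for $j>r$ by (2.1) and (2.2). By the dual Jacobi–Trudi identity, every Schur function with more than $r$ rows lies in the ideal generated by these $e_j$. This proves (b). ∎

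In the Hilb case, $E=O[y]/(f)$ for a Weierstrass polynomial $f$, so $\operatorname{Hom}_O(E,O)\cong E$. Duality exchanges sublattices and overlattices of $E$ and preserves the isomorphism class of $M/xM$. Thus in both cases
$$\Phi_{C,D}=\sum_M\operatorname{wt}(M)\,\chi(M/xM),\tag{2.3}$$
summed over $y$-stable $O$-lattices $M$ in $K=E[1/x]$, with the following weights.

* Quot: $\operatorname{wt}(M)=t^{\ell(E/M)}$ if $M\subset E$, and $0$ otherwise.
* Hilb: $\operatorname{wt}(M)=t^{\ell(M/E)}$ if $1\in M$, and $0$ otherwise.

## 3. Adding a smooth branch

For $N\ge1$, define an operator on $\Lambda$ by
$$\mathcal D_Ng=\frac1{1-t}\,[z^N]\ \operatorname{Exp}[(1-t)zX]\ g\!\left[QX+\frac{1-Q}z\right].$$

**Proposition 3.1.** *Let $D=\{x=0\}$, $n=C\cdot D$ and $L=\{x=y^N\}$, where $N>n(n+1)$. Then $F_{C+L,D}=\mathcal D_NF_{C,D}$.*

*Proof.* We drop $D$ from the notation. The claim is
$$(1-t)\Phi_{C+L}[W]=[z^N]\operatorname{Exp}[zW]\ \Phi_C\big[QW+(1-Q)(1-t)/z\big].\tag{3.1}$$

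**Step 1: lattices on $C+L$.** The Weierstrass equation $f=y^n+xh$ of $C$ kills $K$. Hence $x-y^N$ acts on $K$ as $x(1+hy^{N-n})$, and $(x-y^N)M=xM$ for every $y$-stable lattice $M\subset K$.

The ambient space for $C+L$ is $K\oplus k((y))$, where $x$ acts on the second summand by $y^N$. A stable lattice in it is determined by three things: its projection $M\subset K$, its intersection $y^bk[[y]]$ with the second summand, and an $A$-linear gluing map $M\to k((y))/y^bk[[y]]$.

Put $I=k((y))/k[[y]]$. After multiplication by $y^{-b}$, the gluing map is an arbitrary $k[[y]]$-linear map $\xi:M/xM\to I$. So stable lattices are triples $(M,b,\xi)$ with $b\in\mathbb Z$. We have
$$(M',b',\xi')\subset(M,b,\xi)\iff M'\subset M,\quad b'\ge b,\quad \xi|_{M'}=y^{b'-b}\xi',$$
and $x\cdot(M,b,\xi)=(xM,\,b+N,\,\xi\circ x^{-1})$. The weight of $(M,b,\xi)$ is
$$\begin{cases}\operatorname{wt}(M)\,t^b&\text{if }b\ge0\text{ and }y^b\xi=0&\text{(Quot)},\\ \operatorname{wt}(M)\,t^{n-b}&\text{if }1\in M\text{ and }\xi(1)=y^{-b}\text{ in }I&\text{(Hilb)},\end{cases}\tag{3.2}$$
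and is zero otherwise. The second line uses that the local ring of $C+L$ meets $k((y))$ in $f(y^N,y)k[[y]]=y^nk[[y]]$.

Each such lattice has at most $n+1$ generators. By Lemma 2.1(b) and the Pieri rule, both sides of (3.1) involve only Schur functions with at most $n+1$ rows. We may therefore work in $r=n+1$ variables.

**Step 2: reduction to one term.** Consider a chain $(M_i,b_i,\xi_i)_{0\le i\le r}$ whose last member is $x$ times the first. Put $\alpha_i=\ell(M_{i-1}/M_i)$ and $\beta_i=b_i-b_{i-1}$. The chain contributes $w^{\alpha+\beta}$, and $|\beta|=N$. The conditions on the gluing maps are
$$\xi_{i-1}|_{M_i}=y^{\beta_i}\xi_i,\qquad \xi_r=\xi_0\circ x^{-1}.\tag{3.3}$$
For any $\beta\in\mathbb Z_{\ge0}^r$, let
$$c_\beta=(1-t)\sum\operatorname{wt}(M_0,b_0,\xi_0)\,w^\alpha,$$
summed over $b_0$, the chains $M_\bullet$, and the solutions of (3.3). Then $(1-t)\Phi_{C+L}=\sum_{|\beta|=N}c_\beta w^\beta$.

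Since $y^n\xi_i=0$, the polynomial $c_\beta$ depends only on the numbers $\min(\beta_i,n)$. Hence $\sum_\beta c_\beta w^\beta z^{|\beta|}$ is a polynomial in $z$ of degree at most $nr$, divided by $\prod_i(1-zw_i)$. Partial fractions give
$$(1-t)\Phi_{C+L}=\sum_iB_i(w)\,w_i^N\qquad(N>nr),$$
with rational functions $B_i$ independent of $N$. The left side is symmetric for all these $N$, so permuting the variables permutes the $B_i$.

In Step 3 we show that
$$c_\beta=\Phi_C\big[(1-t+Qt)w_1+Q(w_2+\dots+w_r)\big]\quad\text{whenever }\beta_1\ge n.\tag{3.4}$$
This determines the residue at $z=1/w_1$. By symmetry,
$$B_i=\frac{\Phi_C[QW+(1-Q)(1-t)w_i]}{\prod_{j\ne i}(1-w_j/w_i)}.$$
Now (3.1) follows from the identity $h_s=\sum_iw_i^s\prod_{j\ne i}(1-w_j/w_i)^{-1}$.

**Step 3: proof of (3.4).** If $\beta_1\ge n$, the first equation of (3.3) says that $\xi_0$ factors through $G=M_0/M_1$. Any such $\xi_0$ determines $\xi_r$, which vanishes on $xM_1$. For $i=r,\dots,2$ in turn, $\xi_{i-1}$ is any extension of $y^{\beta_i}\xi_i$ from $M_i/xM_1$ to $M_{i-1}/xM_1$. Since $I$ is injective, there are $q^{\alpha_i}$ choices. So each $\xi_0\in\operatorname{Hom}(G,I)$ extends to exactly $q^{n-\alpha_1}$ solutions.

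*Quot case.* Summing (3.2) over $b_0$ and multiplying by $1-t$ gives $\operatorname{wt}(M_0)\,t^{\ell(k[y]\xi_0)}$. By Möbius inversion and $\operatorname{Hom}(G,I)\cong G$,
$$\sum_{\xi_0}t^{\ell(k[y]\xi_0)}=\sum_{H'\subset H\subset G}t^{\ell(H)}\operatorname{mob}(H/H')\,q^{\ell(H')}=\chi(G)[1-t+qt].$$
Together with (2.1), this gives (3.4) with $Q=q$.

*Hilb case.* Let $e$ be the length of the submodule $(M_1+E)/M_1\subset G$ generated by $1$. The equation $\xi_0(1)=y^{-b_0}$ has $q^{\alpha_1-e}$ solutions if $b_0\le e$, and none otherwise. Therefore
$$c_\beta=\sum_{M_\bullet,\ 1\in M_0}t^{\ell(M_0/E)}(qt)^{n-e}w^\alpha .$$
Möbius inversion gives
$$(qt)^{n-e}=\sum_{\substack{M_1\subset M''\subset M'\subset M_0\\ 1\in M''}}\operatorname{mob}(M'/M'')\,(qt)^{n-\ell(M'/M_1)}.$$
Now rotate the refined chain so that it starts at $M''$:
$$M''\supset M_1\supset\dots\supset M_r=xM_0\supset xM'\supset xM''.$$
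This is a bijection onto all chains of this shape with $1\in M''$. The summand becomes
$$\operatorname{wt}(M'')\cdot w_1^{\ell(M''/M_1)}\prod_{i\ge2}(qtw_i)^{\alpha_i}\cdot(qt^2w_1)^{\ell(M_0/M')}\cdot\operatorname{mob}(M'/M'')(tw_1)^{\ell(M'/M'')}.$$
By (2.1)–(2.3), the sum is $\Phi_C[w_1+qt(w_2+\dots+w_r)+qt^2w_1-tw_1]$. This is (3.4) with $Q=qt$. ∎

## 4. Blowing up is linear

**Proposition 4.1.** *In each of the two cases there is a degree-preserving $\mathbb K$-linear operator $\mathcal N$ on $\Lambda$, independent of the curve, such that Theorem B holds with $\mathcal N$ in place of $\nabla$.*

The operator $\mathcal N$ is allowed to depend on the field $k$.

### 4.1. A spanning lemma

Let $\bar V$ be a finite-dimensional $k$-vector space graded by $\mathbb R/\mathbb Z$, and let $\bar G$ be its group of graded automorphisms. Fix a degree $\rho$, and consider pairs $(\gamma,v)\in\operatorname{End}(\bar V)_\rho\times\bar V_0$. A *flag* is a decreasing filtration $(V^j)_{j\in\mathbb Z}$ by graded subspaces, going from $\bar V$ to $0$. A flag defines two subspaces of pairs:
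$$\mathfrak u=\{\gamma V^j\subset V^{j+1}\ \forall j,\ \ v\in V^0\},\qquad \mathfrak u'=\{\gamma V^j\subset V^{j}\ \forall j,\ \ v\in V^0\}.$$

**Lemma 4.2.** (a) *The $\bar G$-averages of the functions $1_{\mathfrak u}$ span the invariant functions supported on pairs with $\gamma$ nilpotent.*

(b) *Let $\rho=0$, and take Fourier transforms in $\gamma$ using the trace form. The averages of the functions $1_{\mathfrak u'}$ span the invariant functions whose Fourier transform is supported on pairs with $\gamma$ nilpotent.*

*Proof.* We use the flag familiar from the enhanced nilpotent cone [AH]. Given $(\gamma,v)$ with $\gamma$ nilpotent, let $\mathfrak z\subset\operatorname{End}(\bar V)$ be the full centralizer of $\gamma$. For $j>0$, put
$$V^0=\mathfrak zv,\qquad V^j=\gamma^jV^0,\qquad V^{-j}=(\gamma^j)^{-1}(V^0).$$
These subspaces are graded and $\mathfrak z$-stable. Let $\mathfrak p\subset\operatorname{End}(\bar V)$ be the stabilizer of this flag, and let $\mathfrak n$ be its nilradical.

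Forget the grading and split $\bar V$ into Jordan blocks $J_a$ of sizes $\lambda_a$. Then $V^0=\bigoplus\gamma^{\nu_a}J_a$ with $0\le\nu_a\le\lambda_a$. The block $J_a$ contributes one dimension to $V^j/V^{j+1}$ for each integer $j$ in $I_a=[-\nu_a,\lambda_a-\nu_a)$.

If $\lambda_a\le\lambda_b$, then $\mathfrak z$ contains a surjection $J_b\to J_a$ and an injection $J_a\to J_b$. Both preserve $V^0$, which forces $I_a\subset I_b$. Hence
$$\dim\mathfrak p/\mathfrak n=\sum_{a,b}|I_a\cap I_b|=\sum_{a,b}\min(\lambda_a,\lambda_b)=\dim\mathfrak z .$$
So $\operatorname{ad}\gamma:\mathfrak p\to\mathfrak n$ is onto, and its kernel $\mathfrak z$ maps onto $V^0$. Thus $\eta\mapsto([\eta,\gamma],\eta v)$ maps $\mathfrak p$ onto $\mathfrak n\times V^0$. It therefore maps the degree-zero part of $\mathfrak p$ onto $\mathfrak u$.

It follows that, over $\bar k$, the orbit of $(\gamma,v)$ contains a dense subset of $\mathfrak u$. Every point of $\mathfrak u$ then lies in this orbit or in an orbit of smaller dimension. Stabilizers are open subsets of affine spaces, hence connected. By Lang's theorem, geometrically conjugate pairs are conjugate over $k$. Induction on orbit dimension proves (a).

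Part (b) follows because the Fourier transform of $1_{\mathfrak u'}$ is a nonzero multiple of $1_{\mathfrak u}$. ∎

### 4.2. The Hilb case

Let $V=k((x))^n$ and $\mathfrak g=\operatorname{End}V$. For a monic $f\in O[y']$ of degree $n$, identify $k((x))[y']/(f)$ with $V$ through the basis $1,y',\dots,y'^{\,n-1}$. Let $\gamma_f$ be multiplication by $y'$, and let $v_0=1$. For a locally constant, compactly supported function $\phi$ on $\mathfrak g\times V$, put
$$\mathcal I_\phi(f)=\int_{GL(V)}\phi(g^{-1}\gamma_fg,\ g^{-1}v_0)\ t^{-\operatorname{val}\det g}\,dg\ \in\mathbb K .$$
This is well defined, because on the support of the integrand $gO^n$ contains a fixed lattice. Translating $\phi$ by $h\in GL(V)$ multiplies $\mathcal I_\phi$ by a power of $t$. This power is trivial if $h$ lies in a compact subgroup.

For $p\in\mathbb R^n$, define the valuation $\nu_p(\sum a_ie_i)=\min_i(\operatorname{val}a_i+p_i)$. For $\rho\in\mathbb R$, put
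$$\mathfrak g_{p,\rho}=\{\gamma:\operatorname{val}\gamma_{ij}+p_i-p_j\ge\rho\},\qquad U_{p,\rho}=\mathfrak g_{p,\rho}\times\{v:\nu_p(v)\ge0\}.$$
Define $\mathfrak g^+_{p,\rho}$ and $U^+_{p,\rho}$ by making all inequalities strict. Then
$$U_{p,\rho}/U^+_{p,\rho}=\operatorname{End}(\bar V)_\rho\times\bar V_0,$$
where $\bar V=k^n$ is graded by $\deg e_i=p_i \bmod\mathbb Z$. The group $\bar G$ lifts to a finite subgroup of $GL(V)$ preserving $\nu_p$.

Every flag in $\bar V$ is $\bar G$-conjugate to $V^j=\langle e_i:d_i\ge j\rangle$ for some $d\in\mathbb Z^n$. For this flag and small $\varepsilon>0$,
$$\text{the preimages of }\mathfrak u\text{ and }\mathfrak u'\text{ are }U_{p+\varepsilon d,\,\rho+\varepsilon}\text{ and }U_{p+\varepsilon d,\,\rho}.\tag{4.1}$$

Let $\mathcal C_{p,\rho}$ be the space of functions on $U_{p,\rho}/U^+_{p,\rho}$, pulled back and extended by zero to $\mathfrak g\times V$. We define two kinds of $\mathbb K$-vector spaces of functions of $f$:

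* $\mathcal W_\rho$ is spanned by the $\mathcal I_\phi$ with $\phi\in\mathcal C_{p,\rho}$, for all $p$.
* $\mathcal W$ is spanned by the integrals of the indicator functions of $U_{p,0}$, for all $p$.

Translation by diagonal matrices shows that $p\in[0,1)^n$ suffices in both definitions.

**Lemma 4.3 (homogeneity).** *$\mathcal W_\rho\subset\mathcal W$ for all $\rho<0$.*

*Proof.* For $(p',\rho')$ near $(p,\rho)$, we have
$$U^+_{p,\rho}\subset U^+_{p',\rho'}\subset U_{p',\rho'}\subset U_{p,\rho},$$
so $\mathcal C_{p',\rho'}\subset\mathcal C_{p,\rho}$. By compactness of $[0,1]^n$, $\mathcal W_{\rho'}\subset\mathcal W_\rho$ for all $\rho'$ near $\rho$. Hence the set $\mathcal B=\{\rho<0:\mathcal W_\rho\not\subset\mathcal W\}$ is closed in $(-\infty,0)$.

Next let $(p',\rho')$ be near $(p,0)$ with $\rho'<0$, and let $\phi\in\mathcal C_{p',\rho'}\subset\mathcal C_{p,0}$. Then $\phi$ is invariant under translation by $\mathfrak g_{p',0}\subset\mathfrak g^+_{p',\rho'}$. The image of $\mathfrak g_{p',0}$ in $\operatorname{End}(\bar V)_0$ is a parabolic subalgebra, so the Fourier transform of $\phi$ is supported on nilpotent elements. Averaging over $\bar G$ and applying Lemma 4.2(b) and (4.1) gives $\mathcal I_\phi\in\mathcal W$. By compactness again, $\mathcal B$ is bounded away from $0$.

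So if $\mathcal B$ is nonempty, it has a largest element $\rho<0$. Let $\phi\in\mathcal C_{p,\rho}$. A conjugate $\gamma\in\mathfrak g_{p,\rho}$ of $\gamma_f$ has bounded powers, because $f\in O[y']$. Therefore $\gamma^j\in\mathfrak g^+_{p,j\rho}$ for large $j$, which says that the image of $\gamma$ in $\operatorname{End}(\bar V)_\rho$ is nilpotent.

We may thus restrict $\phi$ to the nilpotent locus and average it over $\bar G$ without changing $\mathcal I_\phi$. Lemma 4.2(a) and (4.1) now give $\mathcal I_\phi\in\mathcal W_{\rho+\varepsilon}\subset\mathcal W$ for small $\varepsilon>0$. This contradicts $\rho\in\mathcal B$. ∎

Now let $C$ be transversal to $D$, with Weierstrass equation $f_C$ of degree $n$. Its strict transform is given by the monic polynomial $f=x^{-n}f_C(x,xy')\in O[y']$, and $y$ acts as $x\gamma_f$.

Let $p\in[0,1)^n$ have coordinates occurring, in increasing order, with multiplicities $\alpha$. The translates under $GL(V)$ of the chain $\{\nu_p\ge c\}_{0\le c\le1}$ are exactly the lattice chains of type $\alpha$. By the overlattice description (2.3), up to a nonzero volume constant:

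* the integral of $1_{U_{p,0}}$ is the coefficient of $w^\alpha$ in $\Phi(O[y']/(f),y')$, which is the product of the local series of the strict transform;
* the integral of $1_{U_{p,-1}}$ is the coefficient of $w^\alpha$ in $t^{-\binom n2}\Phi_{C,D}$.

The exponent $\binom n2$ is the colength of $O[xy']$ in $O[y']/(f)$. By Lemma 4.3 with $\rho=-1$, the second family of coefficients consists of linear combinations of the first, with scalars independent of $f$. This proves Proposition 4.1 in the Hilb case.

### 4.3. The Quot case

The module $E\cong O^n$ is unchanged by blowing up. If $y'=y/x$ acts as $\gamma\in\mathfrak{gl}_n(O)$, then $y$ acts as $x\gamma$. We must show that $\Phi(E,x\gamma)$ depends linearly on $\Phi(E,\gamma)$. We prove this for all $\gamma\in\mathfrak{gl}_n(O)$. Bars denote reduction modulo $x$.

Fix $\alpha$, and let $a(\gamma)$ be the coefficient of $w^\alpha$ in $\Phi(E,x\gamma)$. Let $c(\gamma)$ be the part of this sum coming from chains with $O[\gamma]M_0=E$. Grouping chains by $M'=O[\gamma]M_0$ gives
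$$a(\gamma)=\sum_{\gamma M'\subset M'\subset E}t^{\ell(E/M')}\,c(\gamma|_{M'}).\tag{4.2}$$
It suffices to show that $c(\gamma)$ is a fixed linear combination of the coefficients $\chi_\beta(\bar\gamma)$ of $\chi(\bar E)$, where $\bar E$ is a module through $\bar\gamma$.

**The value $c(\gamma)$ depends only on $\bar\gamma$.** Fix $\bar\gamma$. Fix also a chain $M_\bullet$ of $O$-lattices in $E$ such that the image $U$ of $M_0$ in $\bar E$ generates $\bar E$ under $\bar\gamma$. The set of lifts $\gamma$ for which $x\gamma$ preserves the chain is a union of cosets of $\mathfrak a=x\operatorname{Hom}_O(E,M_0)$.

Put $\Gamma_d=1+x^d\mathfrak{gl}_n(O)$. We count chains one $\Gamma_1$-orbit at a time. It is then enough to show, for each lift $\gamma_1$, that the volume of $\{g\in\Gamma_1:g^{-1}\gamma g\in\gamma_1+\mathfrak a\}$ does not depend on the lift $\gamma$. Set
$$S_d=\{g\in\Gamma_1:\ g^{-1}\gamma g\in\gamma_1+\mathfrak a+x^d\mathfrak{gl}_n(O)\}.$$
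Then $S_1=\Gamma_1$, each $S_d$ is right $\Gamma_d$-invariant, and $S_d$ is the set in question for large $d$.

Let $\mathfrak a_d$ be the reduction of $x^{-d}\mathfrak a\cap\mathfrak{gl}_n(O)$. It contains $\operatorname{Hom}(\bar E,U)$. For $g\in S_d$, the element $g(1+x^d\eta)$ lies in $S_{d+1}$ exactly when $[\bar\gamma,\bar\eta]$ lies in a prescribed coset of $\mathfrak a_d$.

A matrix that commutes with $\bar\gamma$ and kills $U$ is zero. By trace duality,
$$[\bar\gamma,\mathfrak{gl}_n(k)]+\operatorname{Hom}(\bar E,U)=\mathfrak{gl}_n(k).$$
Hence $\operatorname{vol}S_{d+1}=q^{-\operatorname{codim}\mathfrak a_d}\operatorname{vol}S_d$, independently of $\gamma$.

**The function $c$ is a combination of the $\chi_\beta$.** Let $\mathcal U$ be the complex span of the $\chi_\beta$. By Lemma 4.2(b), with $\bar V$ concentrated in one nonzero degree, $\mathcal U$ consists of the class functions on $\mathfrak{gl}_n(k)$ whose Fourier transform has nilpotent support.

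For a class function $\phi$ on $\mathfrak{gl}_n(k)$, let $(\mathcal T\phi)(\bar\gamma)$ be the average, over all lifts $\gamma$, of
$$\sum_{\gamma M'\subset M'\subset E}t^{\ell(E/M')}\phi(\gamma|_{M'/xM'}).$$
Then $\mathcal T=1+O(t)$. By (4.2), $\mathcal Tc$ is the average of $a$.

Fix a lattice chain and $e\in\{0,1\}$. The elements $\gamma\in\mathfrak{gl}_n(O)$ for which $x^e\gamma$ preserves the chain form an $O$-submodule $\mathfrak s$. Averaging $1_{\mathfrak s}$ over lifts gives a multiple of $1_{\bar{\mathfrak s}}$.

The lattice $E$ and the chain lie in a common apartment. So, in a suitable basis of $E$, the chain consists of balls for some $\nu_p$. The matrix units $E_{ij}$ with $p_i\ge p_j$ then lie in $\mathfrak s$. Thus $\bar{\mathfrak s}$ contains a Borel subalgebra, and the Fourier transform of $1_{\bar{\mathfrak s}}$ has nilpotent support.

Summing over chains gives $\mathcal T\chi_\beta\in\mathcal U[[t]]$ (take $e=0$) and $\mathcal Tc\in\mathcal U[[t]]$ (take $e=1$). Hence $\mathcal T^{-1}=\sum_j(1-\mathcal T)^j$ preserves $\mathcal U[[t]]$, and $c\in\mathcal U[[t]]$. This completes the proof of Proposition 4.1. ∎

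## 5. Identifying the operator

From now on, the argument is the same in both cases.

### 5.1. The evaluation pairing

Define
$$\operatorname{ev}_\lambda(g)=g\Big[Q^{|\lambda|}\Big(\frac{1-u}{1-t}+\sum_i(Q^{-\lambda_i}-1)t^{i-1}\Big)\Big],\qquad \epsilon=\operatorname{ev}_\emptyset .$$
Define a bilinear pairing $\Lambda\times\Lambda\to\mathbb K[u]$ by
$$\langle P_\lambda,g\rangle=\epsilon(P_\lambda)\operatorname{ev}_\lambda(g).$$
By Lemma 2.1, $Z_C=\epsilon(F_{C,D})=\langle1,F_{C,D}\rangle$ for every $D$.

Let $m\ge2$. At $u=t^m$, the pairing descends to the ring $\Lambda_m$ of symmetric polynomials in $m$ variables. For $\lambda$ with at most $m$ rows, $\operatorname{ev}_\lambda$ becomes evaluation at
$$\mathbf x_\lambda=(Q^{|\lambda|-\lambda_i}t^{i-1})_{i\le m}.$$
These points are Zariski dense and $P_\lambda(\mathbf x_\emptyset)\ne0$. So the pairing on $\Lambda_m$ is nondegenerate.

Put $P^\circ_\lambda=P_\lambda/P_\lambda(\mathbf x_\emptyset)$ and $A_i=\prod_{j\ne i}\frac{X_i-tX_j}{X_i-X_j}$. We use Macdonald's symmetry and Pieri formulas [Mac, VI.6] with parameters $(Q^{-1},t^{-1})$, which give the same $P_\lambda$. They read
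$$P^\circ_\lambda(\mathbf x_\mu)=P^\circ_\mu(\mathbf x_\lambda),\qquad p_1P^\circ_\lambda=\sum_iA_i(\mathbf x_\lambda)P^\circ_{\lambda+e_i}.\tag{5.1}$$
Here $A_i(\mathbf x_\lambda)\neq0$ exactly when $\lambda+e_i$ is a partition. The first formula, for all $m$, shows that the pairing is symmetric.

In $m$ variables, partial fractions give
$$\mathcal D_Ng=\sum_iX_i^NA_i\cdot g(QX_1,\dots,QX_{i-1},X_i,QX_{i+1},\dots,QX_m).$$
The substitution in the $i$th term takes $\mathbf x_\lambda$ to $\mathbf x_{\lambda+e_i}$. The ratio of the eigenvalues of $\nabla$ at $\lambda+e_i$ and at $\lambda$ is the $i$th coordinate of $\mathbf x_\lambda$. Comparing with (5.1) for all $m$, we obtain
$$\langle g,\mathcal D_Nh\rangle=\langle\mathcal E_Ng,h\rangle,\qquad\text{where }\mathcal E_N=\nabla^Np_1\nabla^{-N}.\tag{5.2}$$

**Lemma 5.1.** *Let $g\in\Lambda^n$ with $n\ge1$. If $\langle h,g\rangle=0$ in $\mathbb K[u]$ for all $h$ of degree less than $n$, then $g=0$.*

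*Proof.* Put $\mathbf z_\lambda=(Q^{-\lambda_i}t^{i-1})_{i\le m}$. We recall the interpolation lemma of Knop and Sahi (see [Kn]): a symmetric polynomial $\phi$ in $m$ variables, of degree at most $d$, that vanishes at all $\mathbf z_\lambda$ with $|\lambda|\le d$ is zero. To see this, note that $\phi|_{X_m=t^{m-1}}=0$ by induction on $m$. So $\phi=\phi'\prod_i(X_i-t^{m-1})$, and induction on $d$ applies to $\phi'(Q^{-1}X)$.

Take $m=n$. The hypothesis says that $g[\mathbf z_\lambda+\frac{t^n-u}{1-t}]=0$ for $|\lambda|<n$. The difference
$$g\Big[X+\frac{t^n-u}{1-t}\Big]-g\Big[X+\frac{t^n}{1-t}\Big]$$
has degree less than $n$ in $X$ and vanishes at these points. Hence it is zero, and so $g[X-u/(1-t)]=g[X]$. Iterating and setting $X=0$ gives $g[-(u_1+\dots+u_n)/(1-t)]=0$ for independent variables $u_i$. Therefore $g=0$. ∎

### 5.2. Test curves

Call $\mathbf N=(N_1,\dots,N_r)$ *$n$-sparse* if $N_i>(1+n+N_1+\dots+N_{i-1})^2$ for all $i$. Put
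$$B_{\mathbf N}=\sum_i\{y=x^{N_i}\},\qquad B^\vee_{\mathbf N}=\sum_i\{x=y^{N_i}\},\qquad b_{\mathbf N}=\mathcal E_{N_1}\cdots\mathcal E_{N_r}1 .$$
Write $F_{C,x}$ for $F_{C,\{x=0\}}$. If $C\cdot\{x=0\}\le n$ and $\mathbf N$ is $n$-sparse, then Proposition 3.1 and (5.2) give
$$Z_{C+B^\vee_{\mathbf N}}=\epsilon(\mathcal D_{N_r}\cdots\mathcal D_{N_1}F_{C,x})=\langle b_{\mathbf N},F_{C,x}\rangle.\tag{5.3}$$

**Lemma 5.2.** (a) *For each $n$, the $b_{\mathbf N}$ with $\mathbf N$ $n$-sparse of length $r$ span $\Lambda^r$.*

(b) *If $\mathbf N$ is $r$-sparse of length $r$, then $F_{B_{\mathbf N},x}=b_{\mathbf N}$.*

*Proof.* (a) By the Pieri formula,
$$b_{\mathbf N}=\sum_Tc_T\prod_iz_i(T)^{N_i}\,P_{\operatorname{shape}(T)},$$
summed over standard tableaux with $r$ boxes, with every $c_T\neq0$. Here $z_i(T)$ is a monomial in $Q,t$ whose $t$-exponent records the row of the entry $r+1-i$. So distinct tableaux give distinct vectors $(z_i(T))_i$.

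Apply the Vandermonde determinant to $N_r$, then to $N_{r-1}$, and so on. This shows that the functions $\prod_i z_i(T)^{N_i}$ are linearly independent on $n$-sparse sequences. A linear form that kills all the $b_{\mathbf N}$ therefore kills every $P_\lambda$.

(b) We use induction on $r$, the case $r=0$ being trivial. Let $\mathbf N'$ be $r$-sparse of length less than $r$. Apply (5.3) to $B_{\mathbf N}+B^\vee_{\mathbf N'}$, once as stated and once with $x$ and $y$ exchanged:
$$\langle b_{\mathbf N'},F_{B_{\mathbf N},x}\rangle=Z_{B_{\mathbf N}+B^\vee_{\mathbf N'}}=\langle b_{\mathbf N},F_{B_{\mathbf N'},x}\rangle=\langle b_{\mathbf N},b_{\mathbf N'}\rangle.$$
By (a), $F_{B_{\mathbf N},x}-b_{\mathbf N}$ is orthogonal to all functions of degree less than $r$. It vanishes by Lemma 5.1. ∎

**Proof of Theorem B.** Let $\mathbf N$ be $(r+1)$-sparse of length $r$. The strict transform of $B_{\mathbf N}$ is $B_{\mathbf N-\mathbf 1}$, and $\mathbf N-\mathbf 1$ is $r$-sparse. By Proposition 4.1 and Lemma 5.2(b),
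$$\mathcal Nb_{\mathbf N-\mathbf 1}=b_{\mathbf N}=\nabla b_{\mathbf N-\mathbf 1}.$$
The elements $b_{\mathbf N-\mathbf 1}=\nabla^{-1}b_{\mathbf N}$ span $\Lambda^r$. So $\mathcal N=\nabla$. ∎

We record two consequences. First, compute $Z_{B_{\mathbf N}+B^\vee_{\mathbf N'}}$ for sufficiently sparse sequences by (5.3), and also by Theorem B with $D=\{x=y\}$. By Lemma 5.2, this recovers Cherednik's identity in our normalization:
$$\epsilon\big(\nabla(gh)\big)=\langle\nabla g,\nabla h\rangle\qquad(g,h\in\Lambda).\tag{5.4}$$

Second, if $L$ is smooth and transversal to $D$, then
$$F_{cL,D}=P_{(c)}.\tag{5.5}$$
Indeed, the pair $(cL,D)$ is isomorphic to its own transform, so $F_{cL,D}$ is fixed by $\nabla$. It is therefore a multiple of $P_{(c)}$. The multiple is $1$ because $Z|_{u=t}=1$.

## 6. The formula for an arbitrary curve

### 6.1. Slope operators

Fix $m\ge2$, and let $*$ denote the adjoint for the pairing on $\Lambda_m$. For homogeneous $g\in\Lambda_m$ and rational $\mu\ge0$, define operators by the Euclidean algorithm. Let $\Theta_0(g)$ be multiplication by $g$, and put
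$$\Theta_\mu(g)=\nabla\Theta_{\mu-1}(g)\nabla^{-1}\quad(\mu\ge1),\qquad\Theta_\mu(g)=\Theta_{1/\mu}(g)^*\quad(0<\mu<1).$$

To see that these adjoints exist, we use the DAHA of $GL_m$. It is an algebra over $\mathbb Z[Q^{\pm1/2},t^{\pm1/2}]$ generated by $T_1,\dots,T_{m-1}$ and $X_i^{\pm1},Y_i^{\pm1}$. It is bigraded by the degrees in $X$ and in $Y$, and it acts on Laurent polynomials in $X$ over the same ring. Put $\varrho_i=\frac{m+1}2-i$. We need the following standard facts; see [C2] and [C1, §§2.3, 2.4, 3.5].

1. There are automorphisms $\tau_+,\tau_-$ fixing the $T_i$. They generate a projective action of $SL_2(\mathbb Z)$, and they send bidegree $(i,j)$ to $(i+j,j)$ and $(i,i+j)$ respectively. The automorphism $\sigma=\tau_+\tau_-^{-1}\tau_+$ sends $g(Y)$ to $g(X)$ for symmetric $g$.
2. There is an anti-involution $\psi$, denoted $\varphi\circ\iota$ in [C1], with $X_i\leftrightarrow Y_{m+1-i}$ and $T_i\mapsto T_{m-i}$. It satisfies $\psi\tau_\pm\psi=\tau_\mp$. It preserves the coinvariant $\{H\}=(H\cdot1)(t^{-\varrho})$.
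3. For symmetric $g$, $g(Y)P_\lambda=g(Q^{-\lambda}t^{-\varrho})P_\lambda$. In the polynomial representation, $\tau_-$ is conjugation by an operator with eigenvalue $Q^{-(\lambda,\lambda)/2}t^{-(\lambda,\varrho)}$ on $P_\lambda$.

Write $\doteq$ for equality up to a monomial in $Q^{1/2}$ and $t^{1/2}$, and $\deg$ for the degree operator.

**Lemma 6.1.** *The operators $\Theta_\mu(g)$ exist. If $g$ has degree $d$ and $\mu=s/r$ in lowest terms, then*
$$\Theta_\mu(g)\doteq\hat\gamma\big(g(X)\big)\circ Q^{sd\deg},$$
*where $\hat\gamma$ is a word in $\tau_\pm^{\pm1}$ whose matrix has first column $(r,s)$. The monomial depends only on $m,r,s,d$. The same holds with $Q$ an indeterminate.*

*Proof.* Let $H$ commute with the $T_i$ and have bidegree $(i,j)$. Put $\tilde H=H\circ Q^{j\deg}$, acting on symmetric Laurent polynomials.

By fact 3, $\nabla$ is the operator implementing $\tau_-$, multiplied by $Q^{\deg^2/2}\,t^{(m-1)\deg/2}$. So $\nabla\tilde H\nabla^{-1}\doteq\widetilde{\tau_-H}$. Also by fact 3, for $g_1,g_2$ of degrees $d_1,d_2$,
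$$\langle g_1,g_2\rangle=Q^{d_1d_2}\,t^{(m-1)(d_1+d_2)/2}\,\{g_1(Y)g_2(X)\}.$$
By fact 2, $\tilde H^*\doteq\widetilde{\psi H}$ for this pairing on symmetric Laurent polynomials. Moreover,
$$\psi\hat\gamma(g(X))=(\psi\hat\gamma\psi)(g(Y))=(\psi\hat\gamma\psi)\sigma^{-1}(g(X)),$$
and the last word has first column $(s,r)$. The formula follows by induction along the Euclidean algorithm.

It remains to check that these operators preserve $\Lambda_m$. They arise from $g(X)$ by applying $\tau_-$ and $\psi$. The subalgebra generated by the $T_i,X_i,Y_i$, without inverting $X_i$ or $Y_i$, preserves polynomials. It is stable under $\psi$. It is also stable under $\tau_-$, which fixes the $T_i$ and $Y_i$ and sends $X_1$ to $Q^{1/2}Y_1X_1$, since $X_{i+1}=T_iX_iT_i$. ∎

By (5.4), $\Theta_1(g)$ is self-adjoint. So $\Theta_\mu(g)^*=\Theta_{1/\mu}(g)$ for all $\mu>0$.

### 6.2. The formula

Fix coordinates $x,y$. The *slope* of a branch is $\operatorname{ord}y/\operatorname{ord}x$, computed on its normalization. For rational $\mu>0$, let $\Delta_\mu$ be the exceptional curve of the corresponding monomial valuation. Explicitly:

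* $\Delta_1$ is the exceptional curve of the first blow-up.
* For $\mu>1$, $\Delta_\mu$ is the curve $\Delta_{\mu-1}$ for the coordinates $(x,y/x)$.
* For $\mu<1$, $\Delta_\mu$ is the curve $\Delta_{1/\mu}$ for the coordinates $(y,x)$.

The strict transforms of the branches of slope $\mu$ meet $\Delta_\mu$ away from the rest of the total transform of $xy=0$. Let $G_\mu=\prod_pF_{C'_p,\Delta_\mu}$ be the product over these points of intersection.

**Theorem 6.2.** *Let $C$ have $\kappa$ branches, none equal to $\{x=0\}$, and let $q\ge\kappa+2$. Let $\mu_1<\dots<\mu_l$ be the finite slopes of $C$, and let $c\geq0$ be the weight of $\{y=0\}$ in $C$. Then, in both cases and in every $\Lambda_m$,*
$$F_{C,x}=\Theta_{\mu_1}(G_{\mu_1})\cdots\Theta_{\mu_l}(G_{\mu_l})\,P_{(c)}.\tag{6.1}$$

The restriction on $q$ is removed in §6.3.

*Proof.* Define the height of a positive rational number by $\operatorname{ht}(1)=1$, $\operatorname{ht}(1/\mu)=\operatorname{ht}(\mu)$ and $\operatorname{ht}(\mu+1)=\operatorname{ht}(\mu)+1$. Write $\Theta_C$ for the product of operators in (6.1). We prove the following statement by induction on $h$. With $B=c\{y=0\}$ and (5.5), it gives the theorem.

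> If all slopes of $C$ are finite and of height at most $h$, and all slopes of a curve $B$ exceed $h$, then $F_{C+B,x}=\Theta_CF_{B,x}$.

For $h=0$, the curve $C$ is empty. Let $h\ge1$, and write $C=C_-+C_1+C_+$ according to whether the slope is less than, equal to, or greater than $1$. Take a sufficiently sparse $\mathbf N$ of any length, and put $T=B^\vee_{\mathbf N}+C+B$.

The curve $T$ has at most $\kappa+2$ tangent directions, so some line over $k$ is transversal to it. Theorem B and (5.4) give
$$Z_T=\epsilon\nabla(g_-G_1g_+)=\langle\nabla g_-,\ \Theta_1(G_1)\nabla g_+\rangle.$$
Here $g_+$ and $g_-$ are the series of the strict transforms of $C_++B$ and $C_-+B^\vee_{\mathbf N}$, relative to $\Delta_1$.

In the chart $(x,y/x)$, slopes drop by one, and so do heights. The induction hypothesis applies to $g_+$. Together with Theorem B for $B$, it gives
$$\nabla g_+=\Theta_{C_+}F_{B,x}.$$
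The same argument applies in the chart $(y,x/y)$. Exchanging $x$ and $y$ inverts the slopes and reverses their order. So Lemma 5.2(b) gives
$$\nabla g_-=\Theta_{C_-}^*\,b_{\mathbf N}.$$

Thus $Z_T=\langle b_{\mathbf N},\Theta_CF_{B,x}\rangle$ at $u=t^m$. On the other hand, $Z_T=\langle b_{\mathbf N},F_{C+B,x}\rangle$ by (5.3). The $b_{\mathbf N}$ span $\Lambda_m$ and the pairing is nondegenerate, so the statement follows. ∎

### 6.3. Proof of Theorem A

**Large fields.** Let $q\ge\kappa+2$, and fix $m\ge\max(2,C\cdot D)$, so that $F_{C,D}$ is determined by its image in $\Lambda_m$. If $C_{\rm red}\cup D$ has normal crossings, use (5.5). Otherwise, choose $y$ with $\{y=0\}$ transversal to $C+D$ and apply (6.1).

Each resulting pair $(C'_p,\Delta_\mu)$ needs fewer blow-ups than $(C,D)$ to reach normal crossings, so this recursion terminates. The slopes and the types of the new pairs are determined by the type of $(C,D)$.

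Run the same recursion with $Q$ an indeterminate, and call the result $\mathbf F$. Write $(t;Q)_c=\prod_{j=0}^{c-1}(1-Q^jt)$. The integral form $J_{(c)}=(t;Q)_cP_{(c)}$ has coefficients in $\mathbb Z[Q,t]$. The recursion is defined over $\mathbb Q(Q,t)$, so Lemma 6.1 shows that $\prod_i(t;Q)_{c_i}\cdot\mathbf F$ has coefficients in $\mathbb Z[Q^{\pm1},t^{\pm1}]$. The lemma also shows that the recursion commutes with specializing $Q$.

Put $\mathbf\Phi=\mathbf F[W/(1-t)]$. Then $\Phi^{\rm Quot}=\mathbf\Phi(q,t)$ and $\Phi^{\rm Hilb}=\mathbf\Phi(qt,t)$.

The coefficient of $t^jw^\alpha$ in $\mathbf\Phi$ lies in $\mathbb Z[Q^{\pm1}]$. By the Quot case over extensions of $k$, it takes integer values at $Q=q^e$ for all large $e$. It is therefore a polynomial in $Q$. It vanishes for $j<0$, since all these values are then zero.

**All finite fields.** Each coefficient of $\Phi^{\rm Hilb}$ or $\Phi^{\rm Quot}$ counts the points of a projective $k$-scheme of chains, whose formation commutes with field extension. Its count over $\mathbb F_{q^e}$ agrees with the predicted polynomial for all large $e$. By rationality of the zeta function, the difference has the form $\sum_ia_i\omega_i^e$ with distinct nonzero $\omega_i$. Hence the difference vanishes for every $e\ge1$.

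Formula (6.1), in any coordinates, now holds for the universal series, because it holds at infinitely many values $Q=q^e$. So it holds over every finite field. For the same reason, $\mathbf Z=\mathbf\Phi[1-u]$ is independent of $D$. It therefore depends only on the type of $C$.

**Complex curves.** The scheme of chains with $\ell(E/M_0)=j$ depends only on $E/(x,y)^{j+1}E$. We can truncate the parametrizations of the branches without changing this module or the type. We then spread out over a finitely generated subring of $\mathbb C$. After localizing that ring, all closed fibres have the given type, and their schemes of chains are the fibres of one scheme. The point counts of these fibres are given by a single polynomial. Katz's theorem [Ka] says that this polynomial, evaluated at the class of $\mathbb A^1$, is the Hodge–Deligne polynomial of the complex fibre. ∎

**Example.** For $C=\{xy^2=0\}$, Theorem B with (5.4) and (5.5) gives $\mathbf Z=\langle P_{(2)},P_{(1)}\rangle$. At $u=0$ this is
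$$\frac{1-t+Q^2t}{(1-t)^2(1-Qt)}.$$
At $Q=q$, the numerator is Cherednik's colored Hopf link polynomial at $a=0$. At $Q=qt$, the series is
$$1+t+(1+q)t^2+(1+q+q^2)t^3+(1+q+3q^2)t^4+\cdots,$$
which counts the ideals of $A$ containing $xy^2$.

## 7. Superpolynomials

**Proof of Theorem C.** Order the weights so that $c_1$ is the largest. A submodule of $E^{\rm Quot}$ is *standard* if it generates $E^{\rm Quot}$ over $\prod\mathcal O_i$. Cherednik's definition is
$$\mathcal H^{mot}=\sum_{M\text{ standard}}t^{\ell(E/M)}\prod_{j=c_1}^{\operatorname{gen}(M)-1}(1+aq^j).$$
Every submodule of finite colength is standard inside its own span over $\prod\mathcal O_i$, and that span is isomorphic to $E^{\rm Quot}$. Sublattices of $k[[z]]^c$ have generating function $1/(t;q)_c$. Therefore
$$\mathcal H^{mot}(q,t,a)=\frac{\prod_i(t;q)_{c_i}}{(-a;q)_{c_1}}\ \mathbf Z(q,t,-a).\tag{7.1}$$

The right side lies in $\mathbb Z[q][[t,a]]$ and depends only on the type. Standard modules contain the conductor times $E^{\rm Quot}$, so their colengths are bounded independently of the field. So are their numbers of generators. Hence (7.1) is a polynomial.

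*Part 1.* For a reduced curve with $\kappa$ branches, the definition in [C1, §9.4] reads
$$L=\frac{(1-t)^\kappa}{1+a}\,Z_C^{\rm Hilb}\big|_{u=-a}.$$
Theorem A and (7.1) give $L(q,t,a)=\mathcal H^{mot}(qt,t,a)$.

*Part 2.* In [C1, §3.2], a link is presented by a positive tree or a positive pair of trees, labelled by Newton pairs. A tree with root label $[r,s]$ describes a curve all of whose branches have slope $s/r$. The edges leaving the root correspond to the distinct points $p\in\Delta_{s/r}$ on the strict transform. The subtrees describe the pairs $(C'_p,\Delta_{s/r})$. An arrow colored by the row $(c)$ describes $c$ times a smooth transversal branch.

The DAHA pre-polynomial [C1, §3.3] assigns $J_{(c)}$ to such an arrow. At a vertex $[r,s]$, it multiplies the pre-polynomials of the children, applies $\hat\gamma$, and lets the result act on $1$. By Lemma 6.1, this is the recursion (6.1), up to monomials and the scalars $(t;q)_{c_i}$. So the pre-polynomial of a tree is
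$$\tilde{\mathcal P}\doteq\prod_i(t;q)_{c_i}\cdot F^{\rm Quot}_{C,x}.$$

For a pair of trees, the second curve is read with $x$ and $y$ exchanged. If its root label is $[r',s']$, positivity says that $r'/s'<s/r$. At $u=t^m$, formula (6.1) gives
$$Z_C=\langle1,\ \Theta_{r'/s'}(G')\Theta_{s/r}(G)1\rangle=\langle\Theta_{s'/r'}(G')1,\ \Theta_{s/r}(G)1\rangle .$$
Up to the same scalars, this is Cherednik's expression $\{\tilde{\mathcal Q}(Y)\tilde{\mathcal P}(X)\}$, where $\tilde{\mathcal Q}$ is the pre-polynomial of the second tree. If one tree is a single arrow, it represents a coordinate axis, and the factor $P_{(c)}$ in (6.1) gives the same conclusion. If both are single arrows, use Theorem B and (5.4).

The DAHA–Jones polynomial of type $A_{m-1}$ can be computed in $GL_m$ [C1, §3.5]. It is the coinvariant just described, divided by $J_{(c_1)}(t^{\varrho})\doteq(t^m;q)_{c_1}$. By (7.1), it equals $\mathcal H^{mot}(q,t,-t^m)$ up to a monomial, for every $m\ge2$.

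Finally, $\mathcal H^{mot}\in\mathbb Z[q,t,a]$ and $\mathcal H^{mot}(q,0,0)=1$, so it has Cherednik's hat-normalization. These properties characterize $\mathcal H^{daha}$ by [C1, Theorem 3.2]. ∎

**Corollary 7.1.** *For a reduced curve with delta invariant $\delta$, motivic superduality holds:*
$$(qt)^\delta\,\mathcal H^{mot}(t^{-1},q^{-1},a)=\mathcal H^{mot}(q,t,a).$$

*Proof.* Combine Theorem C(1) with the functional equation $q^\delta t^{2\delta}L(q,1/(qt),a)=L(q,t,a)$ of [C1, Theorem 9.4]. ∎

**Corollary 7.2.** *For every reduced complex plane curve germ, the ORS conjecture [ORS, Conj. 2] on Khovanov–Rozansky homology is equivalent to its Quot version [KTr, Conj. 4]. In particular, it holds for $y^n=x^{nk}$ for all $n,k\ge1$.*

*Proof.* Kivinen and Trinh show that their parabolic Hilb-vs-Quot conjecture implies this equivalence, and Theorem A proves that conjecture. They prove the Quot version for $y^n=x^{nk}$ in [KTr, Theorem 5]. ∎
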